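\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\title{On cutting Alexandrov spaces and the curvature of collapsed fibers}
\author{Claude}
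\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification.} Primary 53C20, 53C23. Keywords: Alexandrov space, collapse, almost nonnegative curvature, semi-concave function.}

\begin{document}
\begin{abstract}
We prove that when Alexandrov spaces or Riemannian manifolds collapse under a lower curvature bound, the regular fibers carry metrics that have a uniform lower curvature bound and are uniformly bi-Lipschitz to the ambient distance. In particular, a closed manifold is the fiber of such a collapse if and only if it is almost nonnegatively curved. This answers a question of Kapovitch, Petrunin and Tuschmann that goes back to Yamaguchi's fibration theorem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

Lower curvature bounds behave well under gluing. By a theorem of Perelman \cite{Per91} the double of an Alexandrov space keeps the curvature bound, and Petrunin \cite{Pet97} extended this to two spaces glued along isometric boundaries. Kapovitch, Ketterer and Sturm \cite{KKS} proved that a lower Ricci bound on the two pieces is kept as well. This article is about the opposite operation. We cut a space along level sets of distance functions and look for a lower curvature bound on the cut.

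The question matters most in collapsing theory. Suppose that $n$-dimensional Alexandrov spaces $(X_j,x_j)$ with curvature $\ge\kappa$ converge to a space $(Z,z)$ of dimension $k<n$, and that $z$ is a regular point. Distance coordinates around $z$ lift to maps from a neighborhood of $x_j$ to $\R^k$. The level set $F_j$ through $x_j$ is called the \emph{regular fiber}; details are in Subsection \ref{ss:strainers}. If $X_j$ and $Z$ are closed Riemannian manifolds, then by Yamaguchi's fibration theorem \cite{Yam} $X_j$ is a bundle over $Z$ whose fiber is a smoothing of $F_j$.

Under two-sided curvature bounds the fibers are almost flat. Under a lower bound they have been expected to admit metrics with $\sec\cdot\diam^2\ge-\eps_j$, where $\eps_j\to0$; see \cite{Yam,Fuk,KPT}. The obstacle is that their second fundamental forms are not bounded. For this reason the results on their topology in \cite{Yam,FY,KPT} are obtained by working in a neighborhood of the fiber. Our main theorem provides the expected metrics.

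\begin{theorem}[Regular fibers]\label{main}
Let $(X_j,x_j)$ be $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$ that converge to $(Z,z)$, where $0<k=\dim Z<n$ and $z$ is regular. Let $F_j\subset X_j$ be regular fibers over $z$. Then there is a constant $C$ such that, for all large $j$, $F_j$ carries a metric $d_j$ with the following properties.
\begin{enumerate}[(i)]
\item $(F_j,d_j)$ is a compact $(n-k)$-dimensional Alexandrov space with curvature $\ge-C$. It has no boundary if $X_j$ has none.
\item $d_{X_j}\le d_j\le 2\,d_{X_j}$ on $F_j$. In particular $\diam(F_j,d_j)\to0$.
\end{enumerate}
If the $X_j$ are Riemannian manifolds, then the smooth regular fibers carry Riemannian metrics with the same properties.
\end{theorem}

A closed manifold is \emph{almost nonnegatively curved} if for every $\eps>0$ it has a metric with $\sec\cdot\diam^2\ge-\eps$. Kapovitch, Petrunin and Tuschmann \cite[Section 1.4]{KPT} call a closed manifold $F$ almost nonnegatively curved \emph{in the generalized sense} if, for some $k$, there are complete pointed metrics on $F\times\R^k$ that converge to $\R^k$, have $\sec\ge-1/j$ on the ball of radius $j$, and have regular fibers diffeomorphic to $F$. They left open whether the two notions agree.

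\begin{corollary}\label{cor:kpt}
A closed manifold is almost nonnegatively curved in the generalized sense if and only if it is almost nonnegatively curved.
\end{corollary}

\begin{remark}\label{rem:op}
If the $X_j$ are Riemannian and their curvature operators are uniformly bounded below, then so are the curvature operators of the metrics $d_j$.
\end{remark}

\begin{remark}
One cannot take for $d_j$ the induced length metric, even if all $X_j$ are flat (Example \ref{example}). Note also that when the topology of $F_j$ varies with $j$, the theorem gives one metric on each $F_j$. We do not claim that a single $F_j$ has metrics with $\sec\cdot\diam^2\ge-\eps$ for every $\eps$. That is a gap problem which is already present when $Z$ is a point.
\end{remark}

Theorem \ref{main} comes from a form of the Gauss equation that holds in Alexandrov spaces in every codimension. Recall that $s\in T_xM$ is a \emph{supporting vector} of a semi-concave function $\phi$ if $d_x\phi\le-\la s,\cdot\ra$. For smooth $\phi$ this means $s=-\nabla\phi$.

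\begin{definition}\label{def:corner}
Let $M$ be an Alexandrov space and let $\Omega\subset M\setminus\partial M$ be open. Concave functions $\phi_0,\dots,\phi_k$ on $\Omega$ form a \emph{corner} if there is $b>0$ such that at every $x\in\Omega$
\begin{enumerate}
\item[(C1)] each $\phi_l$ has a supporting vector $s_l$ with $d_x\phi_i(s_l)\ge0$ for all $i\ne l$;
\item[(C2)] there is a unit vector $v$ with $d_x\phi_i(v)\ge b$ for all $i$.
\end{enumerate}
The set $E=\{\phi_0=\dots=\phi_k=0\}$ is the \emph{edge} of the corner.
\end{definition}

For smooth functions, (C1) says that the convex set $\{\min_i\phi_i\ge0\}$ has no obtuse dihedral angles.

\begin{theorem}[Edges]\label{th:edge}
Let $M$ have curvature $\ge\kappa$ and dimension $m\ge k+2$, and let $E$ be the edge of a corner $\phi_0,\dots,\phi_k$. Then $E$, with its induced length metric, is locally isometric to $(m-k-1)$-dimensional Alexandrov spaces without boundary of curvature $\ge\kappa$.
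\end{theorem}

We comment on the proofs. A collapsed space may have no strictly concave function near a fiber, so the fiber need not be an edge inside $X_j$. We add one dimension and pass to $\R\times_{\cosh}X_j$, where the new coordinate supplies strict concavity. We then lift $F_j$ to the graph of a semi-concave function that decreases in the directions in which the coordinates increase. This graph is the edge of a corner, and $d_j$ is its length metric.

Two ingredients of this construction have precedents. Petrunin \cite{Pet09} applied the Gauss equation to level sets of semi-concave functions with pairwise non-acute gradients, in order to bound curvature integrals. Making a domain convex by a conformal change of the metric is a device used, for instance, by Lierl and Sturm \cite{LS}.

In the smooth case Theorem \ref{th:edge} is a short computation. In general we cut one hypersurface at a time, and each cut requires that the boundary of an Alexandrov space inherit its curvature bound, as conjectured in \cite[13.4]{BGP}. The literature covers convex sets in Riemannian manifolds \cite{AKP} and in smoothable spaces \cite{Leb}, leaf spaces \cite{GMP} and polyhedral spaces \cite{LV}. These cases do not suffice for our induction, so we include a proof.

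\subsection{Application to spaces of directions}
Kapovitch \cite{Kap} proved that the spaces of directions of a noncollapsed limit of manifolds are again limits of manifolds with a uniform lower curvature bound. His proof uses strictly concave functions. Our construction removes the noncollapsing assumption, and so gives information about collapse near singular points too.

\begin{theorem}[Spaces of directions]\label{th:links}
Let complete pointed Riemannian $n$-manifolds with $\sec\ge\kappa$ converge to a space $Z$ with $\dim Z\ge2$. Then for every $z\in Z$ the space of directions $\Sigma_z$ is a Gromov--Hausdorff limit of closed Riemannian $(n-1)$-manifolds $N_j$ with $\sec\ge-1/j$.
\end{theorem}

The theorem can be applied repeatedly. Hence every iterated space of directions of $Z$ of positive dimension is a limit of closed manifolds, with the same drop in dimension as for $Z$.

\subsubsection*{Plan of the article}
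Section 2 collects the facts from Alexandrov geometry that we use. In Section 3 we realize fibers as edges and prove Theorem \ref{th:edge} for smooth data. Section 4 develops a second variation formula that holds almost everywhere, and Section 5 applies it to the boundary. The main results are proved in Section 6. The statements about Riemannian manifolds do not depend on Sections 4 and 5.

\section{Preliminaries}

\subsection{Alexandrov spaces}
Our references are \cite{BGP,Pet07}. Alexandrov spaces are complete, geodesic and finite-dimensional. Geodesics are minimizing and have unit speed. We write $\dist_A=d(A,\cdot)$.

Let $\sn=\sn_\kappa$ solve $y''+\kappa y=0$ with $y(0)=0$ and $y'(0)=1$. Put $\cs=\sn'$, $\ct=\cs/\sn$ and $\md(t)=\int_0^t\sn$. Let $\pi_\kappa\in(0,\infty]$ be the first positive zero of $\sn$. Curvature $\ge\kappa$ means that
\begin{equation}\label{eq:cbb}
(\md\circ\dist_p)''\le\cs\circ\dist_p
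\end{equation}
along geodesics. By the globalization theorem it suffices to check this locally. In dimension one we only require the local condition.

Tangent cones are Euclidean cones of curvature $\ge0$. In such a cone put $\la u,v\ra=|u||v|\cos\angle(u,v)$, and let $u\oplus v$ be twice a midpoint of $u$ and $v$. Every concave, positively homogeneous function $\varphi$ satisfies $\varphi(u\oplus v)\ge\varphi(u)+\varphi(v)$. Since the Busemann functions $-\la w,\cdot\ra$ are concave,
\begin{equation}\label{eq:sum}
\la u\oplus v,w\ra\le\la u,w\ra+\la v,w\ra,\qquad |u\oplus v|^2\le|u|^2+2\la u,v\ra+|v|^2 .
\end{equation}
We call $u,v$ \emph{opposite} if $|u|=|v|$ and $\la u,v\ra=-|u|^2$. Nonzero opposite vectors span a line, which splits off. If $\la u,\cdot\ra+\la v,\cdot\ra\le0$, then $u$ and $v$ are opposite, as one sees by evaluating at $u$ and at $v$.

We write $\log_xy$ for the initial direction of any geodesic from $x$ to $y$, multiplied by $d(x,y)$. A point is \emph{regular} if its tangent cone is Euclidean. Almost every point is regular and is joined to a given point by a unique geodesic \cite{OS}.

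\subsection{Semi-concave functions}
A locally Lipschitz function is \emph{$\lambda$-concave} if $f''\le\lambda$ along every geodesic in its domain. It is \emph{semi-concave} if this holds locally for some $\lambda$. We impose no condition at the boundary. The differential $d_xf$ is concave and positively homogeneous. For a distance function, $d_x\dist_A=-\max_\xi\la\xi,\cdot\ra$, where $\xi$ runs over the directions of shortest paths to $A$.

Away from the boundary the following facts hold \cite[Sections 1.3, 2.1]{Pet07}. A semi-concave function has a supporting vector at each point. In particular its differential vanishes at a local minimum. For each vector $v$ there is a vector $v^*$ with $df(v)+df(v^*)\le0$ for all semi-concave $f$. The gradient satisfies $df\le\la\nabla f,\cdot\ra$ and $df(\nabla f)=|\nabla f|^2$. The gradient flow of a concave function is locally $1$-Lipschitz.

\subsection{Boundary and doubling}
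Let $X$ have curvature $\ge\kappa$ and boundary $Y\neq\emptyset$. Put $c=\max\{-\kappa,0\}$, and let $d_Y$ be the induced length metric on $Y$. We use the following results.
\begin{enumerate}
\item[(B1)] A geodesic either lies in $Y$ or meets $Y$ at most in its endpoints. The function $D=\sn_{-c}\circ\dist_Y$ satisfies $D''\le cD$ along geodesics (\cite{Per91}, \cite[3.3.1]{Pet07}).
\item[(B2)] The metrics $d_Y$ and $d$ are locally bi-Lipschitz on $Y$ \cite{PP}.
\item[(B3)] Let $x\in Y$ and $K=T_xX$. Under blow-up at $x$ the set $Y$ converges to $\partial K$, and $d_Y$ converges to the length metric of $\partial K$. With this metric $\partial K$ is the cone over $\partial\Sigma_x$ with its length metric (\cite[1.2]{Pet97}; see also \cite[Theorem 6.10]{DK}).
\item[(B4)] The double of $X$ has curvature $\ge\kappa$ and no boundary \cite{Per91,Pet97}.
\item[(B5)] If $\dim X=2$, then $Y$ is a one-manifold without boundary \cite{BGP}. If moreover $\kappa=1$, its length is at most $2\pi$ \cite[Section 3.3]{Pet07}.
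\end{enumerate}
Every point of an Alexandrov space has arbitrarily small compact neighborhoods that contain all geodesics between their points \cite{Per93,PP}. Suppose that a closed set has interior points, misses the boundary, and contains a geodesic between any two of its points. Then it is an Alexandrov space of the same dimension and curvature bound, and its boundary is its topological boundary \cite{KZ}.

\subsection{Strainers and regular fibers}\label{ss:strainers}
Points $a_i,b_i$, $1\le i\le k$, form a \emph{$(k,\delta)$-strainer} at $x$ if the comparison angles $\tilde\angle a_ixb_i$ exceed $\pi-\delta$ and all other comparison angles between these points at $x$ exceed $\pi/2-\delta$. If $k$ is the dimension and $\delta$ is small, then $(\dist_{a_1},\dots,\dist_{a_k})$ is a $2$-bi-Lipschitz map of a neighborhood of $x$ onto an open subset of $\R^k$. Such \emph{strainer charts} exist at every regular point, for every $\delta$ \cite{BGP}.

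On an open set of strained points let $f_i=\dist_{a_i}$ and $g_i=\dist_{b_i}$, up to additive constants. Directions $\xi_i$ to $a_i$ and $\eta_i$ to $b_i$ are supporting vectors of $f_i$ and $g_i$, and
\begin{equation}\label{eq:strainer}
\begin{gathered}
df_i(\eta_i),\ dg_i(\xi_i)\ge1-\delta,\qquad |df_i(v)+dg_i(v)|\le\delta|v|,\\
df_i(\xi_l),\ df_i(\eta_l),\ dg_i(\xi_l)\ge-\delta\quad(i\ne l).
\end{gathered}
\end{equation}
The bound on $df_i+dg_i$ holds because triangles in $\Sigma_x$ have perimeter at most $2\pi$. The same inequalities hold when $a_i,b_i$ are closed sets and the angle conditions are satisfied by all nearest points.

On a Riemannian manifold we smooth $f_i$ and $g_i$ by convolution with a very small radius \cite{GW}. On a given compact set this changes their values and concavity constants arbitrarily little. All directions to $a_i$ are within $\delta$ of $-\eta_i$. Hence the gradient of the smoothed $f_i$ is within $3\delta$ of $-\xi_i$, and similarly for $g_i$. So the smoothed functions are locally $2$-Lipschitz, and they and their supporting vectors satisfy \eqref{eq:strainer} with $10\delta$ in place of $\delta$.

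\begin{lemma}\label{lem:slope}
Suppose that $f_i,g_i$ are $\lambda$-concave, $\lambda\ge0$, and satisfy \eqref{eq:strainer}. Let $\gamma$ be a geodesic of length $\ell$ in their domain, and suppose that $f_i$ has the same value at both ends. Then $f_i$ and $g_i$ are $(3\delta+\lambda\ell)$-Lipschitz along $\gamma$.
\end{lemma}
\begin{proof}
Along $\gamma$ the derivatives $f_i'$ and $g_i'$ increase by at most $\lambda\ell$, and $|f_i'+g_i'|\le\delta$. So the oscillation of $f_i'$ is at most $2\delta+\lambda\ell$. Its mean value is zero.
\end{proof}

In the setting of Theorem \ref{main}, fix a $(k,\delta)$-strainer at $z$, with $\delta$ small in terms of $k$, and a radius $r$ such that $\bar B_r(z)$ is strained and lies in the strainer chart. Choose points of $X_j$ that converge to the strainer, and normalize the corresponding functions $f_i,g_i$ to vanish at $x_j$. The \emph{regular fiber} is
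\[
F_j=\{x\in B_r(x_j): f_1(x)=\dots=f_k(x)=0\}.
\]
Since the chart of $Z$ is injective, $F_j$ converges to $\{z\}$. So it is compact for large $j$, and its diameter in $X_j$ tends to $0$.

The \emph{smooth regular fiber} is defined in the same way with the smoothed functions. It is diffeomorphic to the fiber of \cite{Yam}. Indeed, Yamaguchi's map is also built from smoothed distance functions, and in suitable coordinates it is $C^1$-close to $(f_1,\dots,f_k)$. The linear interpolation of the two maps consists of submersions with compact zero sets, so Ehresmann's theorem applies.

\section{Applying the hyperbolic cone}

\subsection{First properties of corners}
Let $\phi=(\phi_0,\dots,\phi_k)$ be a corner in $\Omega$ with edge $E$. Put $G=\min_i\phi_i$ and
\[
Q=\{x\in\Omega:\ \phi_i(x)\le0\text{ for all }i,\ \ \bar B_{|G(x)|/b}(x)\subset\Omega\}.
\]
Subfamilies of a corner are corners, and so are the families $\phi-y$ for $y\in\R^{k+1}$. The next lemma is a version of Sharafutdinov's retraction.

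\begin{lemma}\label{lem:retract}
There is a locally $1$-Lipschitz retraction $\Pi:Q\to E$ with $d(x,\Pi x)\le|G(x)|/b$. Moreover, the map $\phi:\Omega\to\R^{k+1}$ is open.
\end{lemma}
\begin{proof}
Follow the gradient flow of the concave function $\min\{G,0\}$. Where $G<0$ we have $|\nabla G|\ge b$ by (C2). So the curve starting at $x\in Q$ reaches $\{G=0\}$ in time at most $|G(x)|/b^2$ and length at most $|G(x)|/b$, and then it stops. Let $\Pi x$ be its endpoint.

Near a point where $\phi_l>0>G$ we have $G=\min_{i\ne l}\phi_i$. At such a point (C1) gives
\[
d\phi_l(\nabla G)\le-\la s_l,\nabla G\ra\le-dG(s_l)\le0 .
\]
Hence no $\phi_l$ becomes positive along the curve, and $\Pi x\in E$.

Now let $x\in\Omega$ and let $v$ be as in (C2). Since $d\phi_i(v^*)\le-b$, there are points $x'$ arbitrarily close to $x$ with $\phi_i(x')<\phi_i(x)$ for all $i$. For every $y$ close enough to $\phi(x)$, the retraction of the corner $\phi-y$ sends $x'$ to a point of $\phi^{-1}(y)$ close to $x$. So $\phi$ is open.
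\end{proof}

\begin{lemma}\label{lem:gauss}
Let $M$ be a Riemannian manifold and let the $\phi_i$ be smooth. Then $E$ is a smooth submanifold, and its curvature operator is at least the restriction of that of $M$. In particular Theorem \ref{th:edge} holds in this case.
\end{lemma}
\begin{proof}
The gradients $\nabla\phi_i$ are pairwise non-acute and lie in an open half-space, so they are linearly independent. For large $s$ their Gram matrix is $s(I-P)$, where $P$ has nonnegative entries and $\|P\|<1$. So the entries $A^{il}$ of its inverse $s^{-1}\sum_mP^m$ are nonnegative.

Let $H_i\le0$ be the Hessian of $\phi_i$. The second fundamental form of $E$ is $-\sum A^{il}H_i\nabla\phi_l$. So the difference of the curvature tensors of $E$ and $M$, evaluated on $u\wedge v$, is
\[
\sum_{i,l}A^{il}\big(H_i(u,u)H_l(v,v)-H_i(u,v)H_l(u,v)\big).
\]
Write $-H_i=\sum_p\alpha_{ip}^2$ with linear forms $\alpha_{ip}$. Then the expression equals $\frac12\sum A^{il}(\alpha_{ip}\wedge\alpha_{lq})(u,v)^2$. The difference of the curvature operators is therefore $\frac12\sum A^{il}(\alpha_{ip}\wedge\alpha_{lq})^{\otimes2}\ge0$.
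\end{proof}

\subsection{Fibers as edges}
Let $X$ have curvature $\ge-1$. The \emph{hyperbolic cone} $M=\R\times_{\cosh}X$ is the set $\R\times X$ with the metric given by
\[
\cosh d((t,x),(t',x'))=\cosh t\cosh t'\cosh d(x,x')-\sinh t\sinh t' .
\]
It has curvature $\ge-1$ (\cite[4.3]{BGP}, \cite{AB}). Its length element is $dt^2+\cosh^2t\,dx^2$. We identify $T_{(t,x)}M$ isometrically with $\R\times T_xX$, so that the projection to $X$ sends $(\theta,v)$ to $v/\cosh t$.

For each geodesic $\gamma$ of $X$ the set $\R\times\gamma$ is a convex strip of the hyperbolic plane. Every geodesic of $M$ lies locally in such a strip. If we write it as $(t,\gamma(\sigma))$, then
\[
(\sinh t)''=\sinh t,\qquad 0\le(\cosh t)''\le\cosh t,\qquad(\sigma'\cosh^2t)'=0,\qquad|\sigma'|\cosh t\le1 .
\]
Let $f$ be $\lambda$-concave on $X$, with $\lambda\ge0$. In the second derivative of $f\cosh t$ the terms containing $(f\circ\gamma)'$ cancel by the third identity. Hence
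\begin{equation}\label{eq:lift}
(f\cosh t)''\le|f|\cosh t+\lambda .
\end{equation}

\begin{proposition}\label{prop:cone}
Let $X$ have curvature $\ge-1$, let $U\subset X\setminus\partial X$ be open, and let $0<\eps\le1$. Let $f_1,\dots,f_k,h$ be locally $2$-Lipschitz functions on $U$ such that
\begin{enumerate}[(a)]
\item $h$ is $\frac1{10}$-concave and $|h|<\frac1{100}$;
\item each $f_i$ is $\frac\eps{100}$-concave and $|f_i|<\frac\eps{1000}$;
\item at each point there are supporting vectors $\xi_i$ of $f_i$ and $\eta$ of $h$ with $|\eta|\le2$ and
\[
df_i(\eta)\ge\eps,\qquad dh(\xi_i)\ge\eps,\qquad df_i(\xi_l)\ge-\eps^2/100\quad(i\ne l).
\]
\end{enumerate}
Then there is a corner in $M$ whose edge $E$ projects homeomorphically onto $F=\{f_1=\dots=f_k=0\}$. It is smooth if the data are smooth.

Let $d_F$ be the length metric of $E$, transferred to $F$. The $d_F$-length of a curve is at least $\sqrt2-2\sup_F|h|$ times its length in $X$. Let $x,x'\in F$ satisfy $\ell=d(x,x')\le\frac1{10}$ and $B_{2\ell}(x)\subset U$. If $h$ and all $f_i$ are $\beta$-Lipschitz along a geodesic from $x$ to $x'$, where $\beta\le10^{-4}\eps^2$, then
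\begin{equation}\label{eq:bilip}
\big|d_F(x,x')-\sqrt2\,\ell\big|\le\big(2\sup\nolimits_F|h|+100\beta/\eps\big)\,\ell .
\end{equation}
\end{proposition}

\begin{proof}
{\bf 1.} Put $L=\eps/10$ and $\Omega=\{|\sinh t-1|<\frac1{10}\}\times U$. On $\Omega$ we have $1.34<\cosh t<1.49$. Define
\[
\phi_0=h\cosh t+1-\sinh t,\qquad \phi_i=f_i\cosh t+L\phi_0\quad(1\le i\le k).
\]
By \eqref{eq:lift}, $\phi_0''\le0.015+0.1-0.9<-\frac12$ and $\phi_i''\le0.0015\,\eps+0.01\,\eps-\frac L2<0$. So these functions are concave. Their differentials are
\[
d\phi_0(\theta,v)=dh(v)-\mu_0\theta,\qquad d\phi_i(\theta,v)=df_i(v)+L\,dh(v)-\mu_i\theta,
\]
where $\mu_0=\cosh t-h\sinh t\in[1,2]$ and $\mu_i=L\mu_0-f_i\sinh t\in[L,2L]$. Thus (C2) holds for the vector $(-1,0)$, with $b=L$.

By \eqref{eq:sum}, the vectors $s_0=(\mu_0,\eta)$ and $s_l=(\mu_l,\xi_l\oplus L\eta)$ support $\phi_0$ and $\phi_l$. We use the superadditivity of differentials and the bound $dh(\eta)\ge-4$. For distinct $i,l\ge1$ they give
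\[
d\phi_i(s_0)\ge\eps-8L,\qquad d\phi_0(s_l)\ge\eps-8L,\qquad d\phi_i(s_l)\ge-\tfrac{\eps^2}{100}+2L\eps-8L^2 .
\]
All three bounds are positive, so (C1) holds.

Since $\partial_t\phi_0\le-1$ and $\phi_0$ changes sign on each vertical segment of $\Omega$, the set $\{\phi_0=0\}$ is the graph of a locally Lipschitz function on $U$. The edge is the part of this graph over $F$. On it $|\cosh t-\sqrt2|\le|\sinh t-1|\le2|h|$. This proves the lower bound on lengths.

{\bf 2.} Let $\gamma$ be the given geodesic and let $(t_0,x),(t_0',x')\in E$. On $\{t_0\}\times\gamma$ we have $|\phi_i|\le2\beta\ell$ for $0\le i\le k$. Hence $|t_0-t_0'|\le2\beta\ell$. Put $t_1=t_0+2\beta\ell/L$, and join the two points by the curve that consists of two vertical segments and $\{t_1\}\times\gamma$.

On this curve $-8\beta\ell/L\le\phi_i\le0$ for all $i$. So $|G|/b\le8\beta\ell/L^2\le\ell/10$, and the curve lies in $Q$. Its length is at most $\ell\cosh t_1+6\beta\ell/L$, and $\cosh t_1\le\cosh t_0+3\beta/\eps$. Applying $\Pi$ gives a curve in $E$ that is not longer. This proves \eqref{eq:bilip}.
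\end{proof}

\section{Second variation at almost every point}

In this section and the next, $X$ is an $n$-dimensional Alexandrov space with curvature $\ge\kappa$, and $c=\max\{-\kappa,0\}$.

\subsection{The distance between two moving points}
The first lemma is due to Perelman \cite{PerDC}; see also \cite{AmB}. We recall the proof because we need product charts.

\begin{lemma}\label{lem:dc}
In a product of strainer charts with small $\delta$ and intervals, a semi-concave function $\varphi$ is locally a difference of concave functions of the coordinates.
\end{lemma}
\begin{proof}
Let $f$ be the chart and let $g$ be the sum of all the functions $g_i$. On an interval factor we use $t$ and $-t$. By \eqref{eq:strainer}, $g\circ f^{-1}$ decreases in each coordinate at rate at least $\frac12$. Writing $\varphi=(\varphi+Ag)-Ag$ with $A$ large, we may assume that $\bar\varphi=\varphi\circ f^{-1}$ is nonincreasing in each coordinate.

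Let $y$ be a midpoint of $x$ and $x'$, and let $\ell=d(x,x')$. In each coordinate $f(y)\ge\frac12(f(x)+f(x'))-C\ell^2$. Therefore
\[
\bar\varphi\big(\tfrac12(f(x)+f(x'))\big)\ge\varphi(y)-C'\ell^2\ge\tfrac12(\varphi(x)+\varphi(x'))-C''\ell^2 .
\]
So $\bar\varphi$ is semi-concave.
\end{proof}

The next lemma is an almost everywhere variant of Petrunin's second variation formula \cite{Pet98}.

\begin{lemma}\label{lem:second}
Let $A$ be either $X$ or a geodesic segment in $X$. For almost every $(x,y)\in X\times A$ with $0<\ell=d(x,y)<\pi_\kappa$ the following holds. The cones $T_xX$ and $T_yA$ are Euclidean, and there is a unique direction $e$ from $x$ to $y$. There are $e'\in T_yA$ with $|e'|\le1$ and a linear map $B:T_yA\to e^\perp$ such that
\begin{equation}\label{eq:B}
\sn^2(\ell)\,|BW|^2\ge|W|^2-\la e',W\ra^2 .
\end{equation}
For $x'\in X$, $y'\in A$, $V=\log_xx'$ and $W=\log_yy'$ we have
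\begin{equation}\label{eq:second}
\begin{split}
d(x',y')\le{}&\ell-\la e,V\ra+\la e',W\ra-\la V,BW\ra\\
&+\tfrac12\ct(\ell)\big(|V|^2-\la e,V\ra^2+|W|^2-\la e',W\ra^2\big)+o(|V|^2+|W|^2).
\end{split}
\end{equation}
If $A=X$, then $-e'$ is the direction from $y$ to $x$, and $Be'=0$.
\end{lemma}
\begin{proof}
The function $d$ is a multiple of the distance to the diagonal in $X\times X$, so it is semi-concave off the diagonal. We apply Lemma \ref{lem:dc} and Alexandrov's theorem on concave functions. At almost every $(x,y)$, the function $d$ then has a second order expansion in a product chart, and its one-sided directional derivatives have the corresponding first order expansion. We may also assume that $x$ and $y$ are regular in $X$ and $A$, and that the two charts have linear differentials there.

Since the differential of $d$ is linear, $e$ is unique. Let $e'$ be the gradient of $\dist_x|_A$ at $y$, and let $-B$ be the mixed block of the Hessian, transferred to the tangent spaces. Then
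\[
d(x',y')-d(x',y)-d(x,y')+d(x,y)=-\la V,BW\ra+o(|V|^2+|W|^2).
\]
Estimating $d(x',y)$ and $d(x,y')$ by \eqref{eq:cbb} gives \eqref{eq:second}.

Let $\xi$ be a direction from $x$ to $y'$. For all $V\in T_xX$,
\[
-\la\xi,V\ra\ge d_x\dist_{y'}(V)=-\la e+BW,V\ra+o(|W|)|V| .
\]
Hence $\xi=e+BW+o(|W|)$. Since $|\xi|=1$, the image of $B$ is orthogonal to $e$. If $A=X$, then $Be'=0$ follows by symmetry. Finally, hinge comparison at $x$ gives
\[
|W|^2=d(y,y')^2\le(d(x,y')-\ell)^2+\sn^2(\ell)\,\angle(\xi,e)^2+o(|W|^2),
\]
which yields \eqref{eq:B}.
\end{proof}

\subsection{Moving a minimum off a null set}
The following is a form of Jensen's lemma. Perturbations of this kind were introduced in Alexandrov geometry by Petrunin; see \cite{ZZ}.

\begin{lemma}\label{lem:jensen}
Let $M$ be an $m$-dimensional Alexandrov space and let $\mathcal N\subset M$ be a null set. Suppose that a semi-concave function $\varphi$ has a local minimum at $z_0\notin\partial M$. For every $\delta>0$ there is a function $\chi=\sum_ls_l\dist_{q_l}^2$, with $q_l\in B_1(z_0)$, $s_l\ge0$ and $\sum_l s_l<\delta$, such that $\varphi+\chi$ has a local minimum in $B_\delta(z_0)\setminus\mathcal N$.
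\end{lemma}
\begin{proof}
Adding a small multiple of $\dist^2_{z_0}$ makes the minimum strict, so a nearby local minimum survives every small perturbation. Next add $\sum s_l\dist^2_{q_l}$, where the $q_l$ are dense in $B_1(z_0)$ and the $s_l$ are positive and very small. The resulting function $\varphi_1$ has a local minimum at a point $z_1$ near $z_0$.

Let $\zeta$ support $\varphi_1-s_l\dist^2_{q_l}$ at $z_1$. Then $\la\zeta,\cdot\ra+\la2s_l\log_{z_1}q_l,\cdot\ra\le0$, so the direction to $q_l$ has an opposite. These directions are dense, so every direction at $z_1$ has an opposite. By the splitting theorem $z_1$ is regular. We make the minimum at $z_1$ strict as before, and keep the name $\varphi_1$.

Let $f=(\dist^2_{a_1},\dots,\dist^2_{a_m})$ for a strainer chart at $z_1$, and fix a small $r>0$. For $s$ in a small cube $[0,\delta']^m$, the function $\varphi^s=\varphi_1+s\cdot f$ attains its minimum over $\bar B_r(z_1)$ at a point $z(s)\in B_{r/10}(z_1)$. Its differential vanishes there. So
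\[
0\le\varphi^s-\varphi^s(z(s))\le C\dist^2_{z(s)}\quad\text{on }\bar B_r(z_1).
\]
Let $d(z(s),z(s'))<R\le r/2$. By the last inequality the oscillation of $(s-s')\cdot f$ on $B_R(z(s))$ is at most $5CR^2$. It is at least $|s-s'|R/C'$, because $f$ is a bi-Lipschitz map onto an open set. Hence $|s-s'|\le C''d(z(s),z(s'))$. The set of points $z(s)$ thus admits a Lipschitz map onto the cube, so it is not contained in $\mathcal N$.
\end{proof}

\subsection{An index form}
The form below bounds from above the second variation of $\int\sqrt{1+a^2}\,ds$ when $a''\le ca$. The point of the lemma is that the estimate \eqref{eq:k} does not involve $v'$.

\begin{lemma}\label{lem:index}
Let $0<s_*<S<\pi_\kappa/2$, and let $v:[0,S]\to\R^n$ be Lipschitz with $w=|v|>1$. Put $a=\sqrt{w^2-1}$ and $e=v/w$, and let $\perp$ denote projection to $e^\perp$. For Lipschitz $W:[0,S]\to\R^n$ define
\[
I(W)=\int_0^S\Big(w|(W')^\perp|^2+2\la v',W\ra\la e,W'\ra+\frac{\la v',W\ra^2}{wa^2}-\kappa w|W^\perp|^2+\frac{ca^2}w|W|^2\Big)ds .
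\]
Then there are a hyperplane $H\subset\R^n$ and a number $\bar k$ with
\begin{equation}\label{eq:k}
\ct S\le\bar k\le\ct\Big(\int_{s_*}^S\frac{ds}w\Big)+2c\int_0^S\frac{a^2}w\,ds
\end{equation}
and the following property. For each $u\in H$ there is a field $W$, linear on $[0,s_*]$, with $W(0)=0$, $W(S)=u$, $\Lip W\le C|u|$ and
\[
I(W)\le\bar k\,\big(|u|^2-\la v(S),u\ra^2\big).
\]
Here $C$ depends only on $\kappa$, $s_*$ and upper bounds for $S$, $w$, $1/a$ and $\Lip v$.
\end{lemma}
\begin{proof}
Choose $k_0\ge\ct s_*$, depending only on these bounds, such that for linear $W$ the integral over $[0,s_*]$ is at most $k_0|W(s_*)|^2$. On $[s_*,S]$ solve
\[
wk'+k^2+\kappa=2ca^2,\qquad k(s_*)=k_0 .
\]
The function $\ct s$ is a subsolution, and $\ct(\int_{s_*}^s1/w)+2c\int_{s_*}^sa^2/w$ is a supersolution. So $k$ exists, $k\ge\ct s\ge\sqrt c$, and $\bar k=k(S)$ satisfies \eqref{eq:k}.

Put $\omega=\la v,W\ra$, $\alpha=\la v',W\ra$, $q=|W|^2-\omega^2$ and $\Xi=w\alpha+ka^2\omega$. On $[s_*,S]$ let $W$ solve the linear equation
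\[
W'=\frac kwW+\beta v,\qquad\text{where}\quad\beta=-\frac{k\omega}w-\frac\Xi{2w^3a^2},
\]
with an initial value $W(s_*)\perp v(s_*)$. Extend $W$ linearly to $[0,s_*]$. The end values $W(S)$ form a hyperplane $H$, and Gronwall's inequality bounds $\Lip W$.

From the equation we get $q'=\frac{2k}wq-2\omega(\alpha+a^2\beta)$. Since $|W^\perp|^2=q+a^2\omega^2/w^2$, the first three terms of the integrand add up to
\[
T=\frac{k^2}wq+\frac{\Xi^2}{w^3a^2}+2w\alpha\beta .
\]
Therefore
\[
T-(kq)'=-\Big(k'+\frac{k^2}w\Big)q+\Xi\Big(\frac\Xi{w^3a^2}+2\beta+\frac{2k\omega}w\Big)-\frac{2k^2a^2\omega^2}w ,
\]
and the middle term vanishes by the choice of $\beta$. The last two terms of the integrand add up to
\[
\frac{-\kappa q+(c-\kappa)a^2|W|^2}w\le\frac{-\kappa q+2ca^2(q+\omega^2)}w .
\]
By the equation for $k$, the integrand is thus at most $(kq)'-2(k^2-c)a^2\omega^2/w\le(kq)'$ on $[s_*,S]$. Since $q(s_*)=|W(s_*)|^2$, we obtain $I(W)\le\bar k\,q(S)$.
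\end{proof}

\section{Semi-concave functions and the boundary}

This section supplies the step in codimension one. Let $Y=\partial X$ and $n\ge2$.

\begin{proposition}\label{prop:boundary}
Every component of $(Y,d_Y)$ is an $(n-1)$-dimensional Alexandrov space without boundary of curvature $\ge\kappa$.
\end{proposition}

We will show that a failure of comparison in $Y$ can be detected at a point that has a normal vector. At such a point, distance functions of $Y$ extend to $X$ with almost optimal concavity.

\subsection{Normal vectors}
Let $x\in Y$ and $K=T_xX$. As in \cite{KKS}, a unit vector $\nu\in K$ is \emph{normal} if it is orthogonal to $\partial K$. We write $\la\cdot,\cdot\ra_\partial$ for the scalar product of the cone $\partial K$ with its length metric.

\begin{lemma}\label{lem:balance}
Let $\zeta\in\partial K$ and $\xi\in K\setminus\partial K$ satisfy $\la\zeta,z\ra_\partial+\la\xi,z\ra\le0$ for all $z\in\partial K$. Then $K=\partial K\times[0,\infty)$, and $\xi=(\bar\xi,\theta)$, where $\theta>0$ and $\bar\xi$ is opposite to $\zeta$.
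\end{lemma}
\begin{proof}
Let $\bar\xi$ be a point of $\partial K$ nearest to $\xi$, and put $\theta=d(\xi,\bar\xi)$. Then $|\xi|^2=|\bar\xi|^2+\theta^2$. In the double of $K$, the point $\bar\xi$ is a midpoint of $\xi$ and its mirror image. So comparison gives $d(z,\bar\xi)^2\ge d(z,\xi)^2-\theta^2$ for $z\in\partial K$, that is, $\la\bar\xi,z\ra\le\la\xi,z\ra$. Using the hypothesis for $z=\zeta$ and $z=\bar\xi$ we find
\[
|\zeta|^2+\la\bar\xi,\zeta\ra+\la\zeta,\bar\xi\ra_\partial+|\bar\xi|^2\le0 .
\]
Both products are at least $-|\zeta||\bar\xi|$. Hence $\zeta$ and $\bar\xi$ are opposite in $K$.

If $\bar\xi=0$, put $\nu=\xi/\theta$. Otherwise $K=\R\times K'$ with $\bar\xi=(r,0)$, and $\partial K=\R\times\partial K'$. As $\bar\xi$ is nearest to $\xi$, we have $\xi=(r,\xi')$ with $d(\xi',\partial K')=|\xi'|=\theta$. In this case put $\nu=(0,\xi'/\theta)$.

In both cases $\nu$ is a unit vector at distance $1$ from $\partial K$. So $\nu$ and its mirror image $\nu'$ span a line, and the double of $K$ splits along it. Points of $\partial K$ are equidistant from $\nu$ and $\nu'$. Points of $K\setminus\partial K$ are strictly closer to $\nu$, since by (B1) a shortest path from such a point to $\nu$ cannot touch $\partial K$. Hence $K=\partial K\times[0,\infty)$.
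\end{proof}

\begin{lemma}\label{lem:flat}
If there is a normal vector at $x_0\in Y$, then $d_Y(x,x')/d(x,x')\to1$ as distinct points $x,x'\in Y$ tend to $x_0$.
\end{lemma}
\begin{proof}
Let $D$ be as in (B1). At $y\in Y$ its differential is the distance to $\partial T_yX$. Fix a small $\eps>0$. Choose a point $o$ near $x_0$ in an almost normal direction. By (B1) we can arrange that $d_yD(\zeta)>1-2\eps$ for all $y\in Y$ close enough to $x_0$, where $\zeta$ is a direction from $y$ to $o$.

Let $y\ne y'$ be points of $Y$ close to $x_0$, labeled so that $d(o,y')\ge d(o,y)$. Let $\xi$ be a direction from $y$ to $y'$. By comparison $\la\xi,\zeta\ra\le\eps$. Then \eqref{eq:sum} gives
\[
dD(\zeta)+\sqrt\eps\,dD(\xi)\le|\zeta\oplus\sqrt\eps\,\xi|\le1+2\eps .
\]
So $\xi$ is within $4\sqrt\eps$ of $\partial T_yX$. By (B3) we can move $y$ in $Y$ so that $d(\cdot,y')$ decreases at a rate greater than $1-16\eps$ with respect to $d_Y$.

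Now minimize $d(y,y')+(1-16\eps)(d_Y(x,y)+d_Y(x',y'))$ over $y,y'\in Y$. If $x,x'$ are close to $x_0$, so is the minimizing pair. By the previous paragraph $y=y'$. Hence $(1-16\eps)\,d_Y(x,x')\le d(x,x')$.
\end{proof}

\subsection{Extending distance functions}

\begin{lemma}\label{lem:extend}
Let $p,x_0\in Y$ and $u=d_Y(p,\cdot)$, with $0<u(x_0)<\pi_\kappa/2$. Suppose there is a normal vector at $x_0$. Let $\rho>1$ and $\lambda>\rho^2\cs u(x_0)$. Then near $x_0$ the function $u$ has a $\rho$-Lipschitz extension $\tilde u$ to $X$ such that $\md\circ\,\tilde u$ is $\lambda$-concave.
\end{lemma}
\begin{proof}
{\bf 1.} By Lemma \ref{lem:flat} there is $r>0$ such that the Lipschitz constant of $u$ on $Y\cap\bar B_r(x_0)$, with respect to $d$, is less than $\rho$. Let $\tilde u$ be the McShane extension
\[
\tilde u(x)=\min\{u(y)+\rho\,d(y,x):\ y\in Y\cap\bar B_r(x_0)\}.
\]
For $x=x_0$ the only minimizer is $y=x_0$. Fix $k_*$ with $\ct u(x_0)<k_*<\lambda/\sn u(x_0)$. There is a neighborhood $O$ of $x_0$ such that for $x\in O$ every minimizer $y$ lies in $B_r(x_0)$ and satisfies
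\[
0<u(y)<\pi_\kappa/2,\qquad d(x,y)<\pi_\kappa/2,\qquad\ct u(y)+\rho c\,d(x,y)<k_* .
\]

Let $\sigma$ be a geodesic in $O\setminus Y$. We claim that if $\psi$ is a $C^2$ function and $\tilde u\circ\sigma-\psi$ has a strict local minimum at an interior parameter $t_0$, then
\begin{equation}\label{eq:visc}
\psi''(t_0)\le k_*\big(1-\psi'(t_0)^2/\rho^2\big).
\end{equation}
The claim implies the lemma. Indeed, it gives
\[
(\md\circ\,\tilde u\circ\sigma)''\le\max\{k_*\sn\tilde u,\ \rho^2\cs\tilde u\}
\]
in the viscosity sense, and the right side is less than $\lambda$ near $x_0$. An arbitrary geodesic near $x_0$ is, after removing its end pieces, a limit of geodesics with endpoints outside $Y$. These miss $Y$ by (B1).

Suppose that \eqref{eq:visc} fails. Choose a compact interval $J$ around $t_0$ on which $t_0$ is the only minimum point and
\begin{equation}\label{eq:fail}
\psi''\ge k_*(1-\psi'^2/\rho^2)+\eps_0\quad\text{for some }\eps_0>0 .
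\end{equation}

{\bf 2.} We replace the constraint of lying in $Y$ by a weight. For $\tau>0$ put $a=D/\tau$ and $w=\sqrt{1+a^2}$, with $D$ as in (B1). Choose $p_\tau\notin Y$ with $d(p,p_\tau)\le\tau$. We minimize
\[
\mathcal E(\gamma,t)=\int_0^Sw(\gamma(s))\,ds+\rho\,d(\gamma(S),\sigma(t))-\psi(t)
\]
over $t\in J$ and unit speed curves $\gamma:[0,S]\to X$ from $p_\tau$ to $\bar B_r(x_0)$.

Since $w=1$ on $Y$, we have $\min\mathcal E\le\tilde u(\sigma(t_0))-\psi(t_0)+O(\tau)$. So minimizers have bounded length and satisfy $\int_\gamma D=O(\tau)$. As $\tau\to0$ they subconverge to curves in $Y$ from $p$ to some point $y$, and $u(y)\le\liminf S$. Comparing with the upper bound, we see that $t\to t_0$, that $y$ is a minimizer for $\sigma(t_0)$, that $S\to u(y)$, and that $\int_\gamma(w-1)\to0$.

Note that $a^2/w\le2(w-1)$. We can therefore fix $s_*>0$ and $\tau>0$ such that every minimizer has the following properties. The parameter $t$ is interior to $J$, the endpoint $\gamma(S)$ lies in $B_r(x_0)$, $s_*<S<\pi_\kappa/2$, the distance $\ell=d(\gamma(S),\sigma(t))$ lies in $(0,\pi_\kappa/2)$, and
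\begin{equation}\label{eq:room}
\ct\Big(\int_{s_*}^S\frac{ds}w\Big)+2c\int_0^S\frac{a^2}w\,ds+\rho c\ell<k_* .
\end{equation}
From now on constants may depend on $\tau$ and $s_*$.

{\bf 3.} Next we discretize. Put $y_0=p_\tau$ and $d_i=d(y_{i-1},y_i)$. Minimize
\[
\mathcal E_N=\sum_{i=1}^N\Big(w(y_i)\,d_i+\frac{\sqrt N}2d_i^2\Big)+\rho\,d(y_N,\sigma(t))-\psi(t)
\]
over $t\in J$ and $y_1,\dots,y_N\in X$ with $y_N\in\bar B_r(x_0)$. Let $\gamma_N$ be a broken geodesic through the minimizing vertices, and let $S_N$ be its length. Below, $o(1)$ refers to $N\to\infty$.

Inscribing polygons in a minimizer of $\mathcal E$ gives $\min\mathcal E_N\le\min\mathcal E+o(1)$. Hence $\max d_i\to0$, and $\sum w(y_i)d_i=\int_{\gamma_N}w+o(1)$. It follows that
\begin{equation}\label{eq:penalty}
\sqrt N\sum d_i^2\to0,
\end{equation}
and that along a subsequence the discrete minimizers converge to a minimizer $(\gamma,t)$ of $\mathcal E$. Length and $\int(w-1)$ are both lower semicontinuous, and their sum converges. So $S_N\to S$.

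For large $N$ no $d_i$ vanishes. Otherwise we delete a repeated vertex and insert the midpoint of a longest edge, of length $l$ say. This changes $\mathcal E_N$ by $-\sqrt N\,l^2/4+O(l^2)<0$.

No vertex lies in $Y$. Otherwise let $y_i$ be the first one that does, and let $\xi^-,\xi^+$ be directions to its two neighbors, where $y_{N+1}=\sigma(t)$. Since $d_{y_i}w=0$, the first variation in $y_i$ shows that $\xi^-$ and $\xi^+$ are opposite. As $d_{y_i}a$ is concave and nonnegative, $d_{y_i}a(\xi^-)=0$. Then $a''\le ca$ gives $a(y_{i-1})=0$, a contradiction.

So the minimum is a local minimum of a semi-concave function at an interior point of $X^N\times\R$. We apply Lemma \ref{lem:jensen}, and keep the notation for the perturbed minimum point. Thus we may assume that Lemma \ref{lem:second} holds for the pairs $(y_{i-1},y_i)$, $2\le i\le N$, and for $(y_N,\sigma(t))$ with $A=\sigma$. By Rademacher's theorem in strainer charts we may also assume that each $d_{y_i}a$ is linear. We take $\delta=\delta_N$ so small that all the above limits persist and $\delta\le N^{-2}\min d_i$.

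{\bf 4.} For $2\le i\le N$ let $B_i$ be the map of Lemma \ref{lem:second} for $(y_{i-1},y_i)$. By \eqref{eq:B} and polar decomposition,
\[
\sn(d_i)B_i=(I+R_i)P_i\quad\text{on }e'^\perp,
\]
where $P_i:e'^\perp\to e^\perp$ is an isometry and $R_i$ is symmetric and nonnegative. Put $P_ie'=e$, $R_ie=0$ and $R_1=0$. We use the maps $P_i$ to identify $T_{y_1}X,\dots,T_{y_N}X$ with $\R^n$. The forward direction of the $i$-th edge becomes a unit vector $e_i$, for $1\le i\le N+1$.

For the last edge Lemma \ref{lem:second} gives a number $e'\in[-1,1]$ and a vector $B\perp e_{N+1}$ with $\sn(\ell)|B|\ge\sqrt{1-e'^2}$. Here and below $\ell=d(y_N,\sigma(t))$.

The function $\mathcal E_N$ is smooth and nondecreasing in the distances and in the values $a(y_i)$. We insert \eqref{eq:second}, the analogous one-point expansions for $d_1$ and for the perturbation, and the bound
\[
a(y')\le a(y_i)+\la\nabla a,W\ra+\tfrac c2\,a(y_i)|W|^2+o(|W|^2),\qquad W=\log_{y_i}y' .
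\]
This bounds the increment of the perturbed function from above by a linear form plus a quadratic form, up to smaller terms. At a minimum the linear form vanishes and the quadratic form is nonnegative.

Put $\mu_i=w(y_i)+\sqrt Nd_i$ and $v_i=\mu_ie_i$ for $i\le N$, and put $v_{N+1}=\rho e_{N+1}$. The vanishing of the linear form says that
\begin{equation}\label{eq:first}
v_{i+1}-v_i=d_i\nabla w(y_i)+O(\delta),\qquad\rho e'=\psi'(t)+O(\delta).
\end{equation}
Let $s_i=d_1+\dots+d_i$, and let $v:[0,S_N]\to\R^n$ be piecewise linear with $v(s_i)=v_{i+1}$. Then $v'=\nabla w(y_i)+o(1)$ on $(s_{i-1},s_i)$. The functions $|v|-w\circ\gamma_N$ are uniformly Lipschitz, and they tend to $0$ in $L^1$ by \eqref{eq:penalty}. So they tend to $0$ uniformly. In particular $w(\gamma(S))=\rho$, and so $a(\gamma(S))>0$.

We check that $a\circ\gamma$ is positive on all of $[0,S]$. Since $|v_i|\ge1$, we have $|e_{i+1}-e_i|\le|v_{i+1}-v_i|$. Also $\nabla w=\frac aw\nabla a$. So by \eqref{eq:first} the derivative of $a\circ\gamma_N$ jumps at $s_i$ by at most $C(d_i\,a(y_i)+\delta)$. In the limit $(a\circ\gamma)''\le C\,a\circ\gamma$ in the sense of distributions. A nonnegative solution of this inequality with an interior zero vanishes identically. As $a\circ\gamma$ is positive at both ends, it is positive everywhere.

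Therefore Lemma \ref{lem:index} applies to $v$, with constants independent of $N$.

{\bf 5.} Let $W$ be a Lipschitz field on $[0,S_N]$ with $W(0)=0$, and let $\vartheta\in\R$. Put $W_i=W(s_i)$ and $\Delta_i=W_i-W_{i-1}$. The nonnegativity of the quadratic form says that
\begin{equation}\label{eq:quad}
\begin{split}
0\le{}&I_N(W)-2\sum_i\frac{\mu_i}{\sn d_i}\la R_iW_{i-1},W_i\ra+\rho\,\mathcal B(W_N,\vartheta)\\
&-\psi''(t)\vartheta^2+C\delta\Big(\vartheta^2+\sum_i|W_i|^2\Big).
\end{split}
\end{equation}
Here, with $\perp$ taken relative to the edge in question and $a,w,\nabla w$ evaluated at $y_i$,
\begin{align*}
I_N(W)=\sum_i\Big[&\frac{\mu_i}{\sn d_i}\Big(|\Delta_i^\perp|^2+(\cs d_i-1)\big(|W_{i-1}^\perp|^2+|W_i^\perp|^2\big)\Big)+\sqrt N\la e_i,\Delta_i\ra^2\\
&+2\la\nabla w,W_i\ra\la e_i,\Delta_i\ra+d_i\Big(\frac{\la\nabla w,W_i\ra^2}{wa^2}+\frac{ca^2}w|W_i|^2\Big)\Big],\\
\mathcal B(W_N,\vartheta)={}&\ct(\ell)\big(|W_N^\perp|^2+(1-e'^2)\vartheta^2\big)-2\vartheta\la W_N,B\ra .
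\end{align*}
Assume that $\Lip W$ and $\vartheta$ stay bounded. Step 4, \eqref{eq:penalty} and the Cauchy--Schwarz inequality on each edge give $I_N(W)\le I(W)+o(1)$.

We have no upper bound for the $R_i$, and we remove them as follows. Suppose $W$ is linear on $[0,s_*]$. Let $\epsilon=\Lip W\cdot\max d_i/s_*$, and let $\mathbf e_1,\dots,\mathbf e_n$ be an orthonormal basis. To \eqref{eq:quad} we add the same inequality for each of the fields $s\mapsto\epsilon s\,\mathbf e_l$, with $\vartheta=0$. The terms without $R_i$ change by $O(\epsilon^2)=o(1)$. The product $\la R_iW_{i-1},W_i\ra$ is replaced by
\[
\la R_iW_{i-1},W_i\ra+\epsilon^2s_{i-1}s_i\operatorname{tr}R_i .
\]
This is nonnegative. For $s_i\le s_*$ the reason is that $W$ is linear. For $s_i>s_*$ we use $s_{i-1}\ge s_*/2$ and $\la R_iW_{i-1},W_i\ra\ge-\frac14|\Delta_i|^2\operatorname{tr}R_i$. Hence
\begin{equation}\label{eq:quad2}
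0\le I(W)+\rho\,\mathcal B(W_N,\vartheta)-\psi''(t)\vartheta^2+o(1).
\end{equation}

{\bf 6.} Let $V$ be the nonnegative multiple of $B$ of length $\sqrt{1-e'^2}$. Choose $\vartheta,\vartheta'$ with $\vartheta^2+\vartheta'^2=1$ such that $\vartheta V+\vartheta'e_{N+1}$ lies in the hyperplane $H$ of Lemma \ref{lem:index}. Let $W$ be the field with this end value. Since $v(S_N)=\rho e_{N+1}$,
\begin{gather*}
I(W)\le\bar k\big(\vartheta^2|V|^2-(\rho^2-1)\vartheta'^2\big),\\
\mathcal B(W_N,\vartheta)\le\frac{2(\cs\ell-1)}{\sn\ell}\vartheta^2|V|^2\le c\ell\,\vartheta^2|V|^2 .
\end{gather*}
For large $N$ we have $\bar k+\rho c\ell\le k_*$, by \eqref{eq:k} and \eqref{eq:room}. By \eqref{eq:first}, $|V|^2=1-\psi'(t)^2/\rho^2+o(1)$. So \eqref{eq:quad2} and \eqref{eq:fail} give
\[
0\le-\eps_0\vartheta^2-(\rho^2-1)\ct(S)\,\vartheta'^2+o(1).
\]
This is impossible, so \eqref{eq:visc} holds.
\end{proof}

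\subsection{Comparison in the boundary}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
{\bf 1.} We use induction on $n$. The case $n=2$ is (B5). Let $n\ge3$ and $x\in Y$. The set $\partial\Sigma_x$ is connected. Otherwise the double of $\Sigma_x$ would have an infinite cyclic cover, which is impossible for a space of curvature $\ge1$ and dimension $\ge2$. By induction $\partial\Sigma_x$ has curvature $\ge1$ and no boundary. For $n=3$ it is a circle of length at most $2\pi$. So $\partial T_xX$ is a cone of curvature $\ge0$ without boundary.

By (B2) the components of $Y$ are proper geodesic spaces. It suffices to prove that they have curvature $\ge\kappa$. The claims about dimension and boundary then follow from (B3).

{\bf 2.} Let $p_0,p_1,p_2\in Y$ have mutual $d_Y$-distances less than $\pi_\kappa/4$. Put $u_i=d_Y(p_i,\cdot)$ and $L=d_Y(p_1,p_2)$. The set $\Gamma=\{u_1+u_2=L\}$ is the union of the geodesics from $p_1$ to $p_2$. We must show that $\md u_0\ge\psi(u_1)$ on $\Gamma$, where $\psi$ is the solution of $\psi''+\kappa\psi=1$ that gives equality at $p_1$ and $p_2$.

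Suppose this fails. Then it also fails if we use the equation $\psi''+\kappa\psi=1+\eps$, for a small $\eps>0$. Subtracting a positive multiple of $\cs$ from this $\psi$, we arrange that $\md u_0-\psi(u_1)$ has minimum $0$ on $\Gamma$ and is positive at $p_1$ and $p_2$. The minimum is not attained at $p_0$ either, because there the second derivative along a geodesic from $p_1$ to $p_2$ would be $-\eps$.

Fix $o\in X\setminus Y$. On a compact neighborhood of $\Gamma$ in $Y$ we minimize
\[
G=\md u_0-\psi(u_1)+\Lambda(u_1+u_2-L)+\Lambda^{-1}\dist_o .
\]
Along a sequence $\Lambda\to\infty$, the minimum points $x=x_\Lambda$ converge to a point of $\Gamma$ where $\md u_0=\psi(u_1)$. So for large $\Lambda$ the point $x$ is a local minimum on $Y$, and the values $u_i(x)$ stay in a compact subset of $(0,\pi_\kappa/2)$. The partial derivatives of $G$ with respect to the $u_i$ at $x$ are
\[
m_0=\sn u_0(x),\qquad m_1=\Lambda-\psi'(u_1(x)),\qquad m_2=\Lambda,
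\]
and they are positive.

{\bf 3.} Let $K=T_xX$. Along a sequence of blow-ups at $x$, shortest paths in $Y$ from $x$ to $p_i$ converge to rays of $\partial K$, with unit directions $\xi_i$. By (B3) and the triangle inequality, a blow-up limit of $u_i-u_i(x)$ is at most $d_{\partial K}(s\xi_i,\cdot)-s$ for every $s>0$. So it is at most $-\la\xi_i,\cdot\ra_\partial$.

Let $\xi$ be a direction from $x$ to $o$. By (B1), $\xi\notin\partial K$. Since $x$ is a local minimum,
\begin{equation}\label{eq:balance}
\sum_im_i\la\xi_i,z\ra_\partial+\Lambda^{-1}\la\xi,z\ra\le0\qquad\text{for all }z\in\partial K .
\end{equation}
Put $\zeta=\Lambda\big((m_0\xi_0\oplus m_1\xi_1)\oplus m_2\xi_2\big)$, with the sums formed in $\partial K$. By step 1 and \eqref{eq:sum}, Lemma \ref{lem:balance} applies. So $K=\partial K\times[0,\infty)$, the two scalar products agree on $\partial K$, and $\xi=(\bar\xi,\theta)$ with $\theta>0$. Moreover
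\begin{equation}\label{eq:balance2}
\Lambda\sum_im_i\la\xi_i,z\ra\ge\la\zeta,z\ra=-\la\bar\xi,z\ra\qquad\text{for all }z\in\partial K .
\end{equation}

Let $\alpha=1+\la\xi_1,\xi_2\ra$. We add \eqref{eq:balance} for $z=\xi_1$ and $z=\xi_2$, and use \eqref{eq:sum}. This gives $(m_1+m_2)\alpha\le m_0\sqrt{2\alpha}+2/\Lambda$. Hence $\alpha=O(\Lambda^{-2})$.

{\bf 4.} For $\rho>1$ and $\lambda_i>\rho^2\cs u_i(x)$, let $\tilde u_i$ be the extensions given by Lemma \ref{lem:extend} at $x$. Let $\tilde G$ be the resulting extension of $G$. The differential $d_x\tilde u_i$ is $\rho$-Lipschitz, and on $\partial K$ it is at most the Busemann function $-\la\xi_i,\cdot\ra$. Following an asymptotic ray from $z$, we get
\begin{equation}\label{eq:du}
d_x\tilde u_i(z,s)\le-\la\xi_i,z\ra+\inf_{l\ge0}\big(\rho\sqrt{l^2+s^2}-l\big)=-\la\xi_i,z\ra+s\sqrt{\rho^2-1}.
\end{equation}
Take $\rho$ so close to $1$ that $\sqrt{\rho^2-1}\,\sum m_i\le\theta/\Lambda$. Then \eqref{eq:balance2} shows that $d_x\tilde G\le0$ on all of $K$. On $\partial K$ we also have $d_x\tilde G\ge0$, so equality holds in \eqref{eq:du} for $s=0$.

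Choose points $x'\in Y$ tending to $x$ such that the directions of the geodesics $[xx']$ of $X$ tend to $\xi_1$. Along these geodesics we bound each $\md\tilde u_i$ by its $\lambda_i$-concavity, and we insert the bounds into $0\le\tilde G(x')-\tilde G(x)$. The first order term is nonpositive. So the second order term gives, with $u_i=u_i(x)$,
\[
0\le\lambda_0-\psi''(u_1)+m_1\frac{\lambda_1-\cs u_1}{\sn u_1}+m_2\frac{\lambda_2-\la\xi_1,\xi_2\ra^2\cs u_2}{\sn u_2}+\frac C\Lambda ,
\]
where $C$ is a concavity constant of $\dist_o$ near $\Gamma$. Letting $\rho\to1$ and $\lambda_i\to\cs u_i$, we obtain
\[
0\le\cs u_0-\psi''(u_1)+2\Lambda\alpha\ct u_2+C/\Lambda .
\]
As $\Lambda\to\infty$ the last two terms tend to $0$, whereas
\[
\cs u_0-\psi''(u_1)=-\eps-\kappa\big(\md u_0-\psi(u_1)\big)\to-\eps .
\]
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove the theorem on edges, and then combine it with Proposition \ref{prop:cone}.

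\begin{proof}[Proof of Theorem \ref{th:edge}]
Put $E_0=\Omega$ and $E_l=\{\phi_0=\dots=\phi_{l-1}=0\}$, so that $E_{k+1}=E$. Fix $x\in E$. We show by induction on $l$ that there is an $(m-l)$-dimensional Alexandrov space $M_l$ of curvature $\ge\kappa$, and a length preserving homeomorphism from a neighborhood of $x$ in $E_l$ onto an open subset of $M_l\setminus\partial M_l$. For $l=0$ take $M_0=M$.

Assume this for some $l\le k$, and identify the neighborhood with its image. Let $A$ be a very small compact neighborhood of $x$ in $M_l$ that contains all geodesics between its points. Put $A^+=A\cap\{\phi_l\ge0\}$.

Consider a geodesic of $M_l$ with endpoints in $A^+$. To its arcs in $\{\phi_l<0\}$ we apply the retraction of Lemma \ref{lem:retract} for the corner $\phi_0,\dots,\phi_l$. The result is a curve in $E_l\cap\{\phi_l\ge0\}$ that stays close to $x$, has the same endpoints, and is not longer. So it is a geodesic of $M_l$, and it lies in $A^+$.

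Since $\phi$ is open, every point of $E_{l+1}$ is a limit of points of $E_l$ with $\phi_l>0$, and also of points of $E_l$ with $\phi_l<0$. Hence $A^+$ is an Alexandrov space of dimension $m-l\ge2$ and curvature $\ge\kappa$, and near $x$ its boundary is $E_{l+1}$. Let $M_{l+1}$ be the component of $\partial A^+$ that contains $x$, with its length metric. By Proposition \ref{prop:boundary} and (B2) it has the required properties, and it has no boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf 1.} Assume first that $X_j$ has no boundary. Put $\eps=1/(2k)$. Let $f_i,g_i$ be the functions of Subsection \ref{ss:strainers}, smoothed in the Riemannian case. Since the strainer constant is small in terms of $k$, they satisfy \eqref{eq:strainer} with some $\delta\le10^{-5}\eps^2$. We multiply all distances by a large constant independent of $j$. After this $X_j$ has curvature $\ge-1$, and on $B_1(x_j)$ the functions $f_i,g_i$ are $\delta$-concave and satisfy \eqref{eq:strainer}.

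Put $U=B_{\eps/2000}(x_j)$ and $h=\frac1k\sum g_i$. By \eqref{eq:sum} the vector $\eta=\frac1k(\eta_1\oplus\dots\oplus\eta_k)$ supports $h$ and has norm at most $2$. By \eqref{eq:strainer} and superadditivity,
\[
df_i(\eta)\ge\frac{1-k\delta}k\ge\eps,\qquad dh(\xi_i)\ge\frac{1-k\delta}k\ge\eps .
\]
So the hypotheses of Proposition \ref{prop:cone} hold.

{\bf 2.} For large $j$ the fiber $F_j$ is a compact subset of $U$, as close to $x_j$ as we like. Let $d_j$ be the metric $d_F$ of Proposition \ref{prop:cone}. By Lemma \ref{lem:slope}, the estimate \eqref{eq:bilip} applies to every pair of points of $F_j$, with $\beta=4\delta$. This gives (ii). In particular $(F_j,d_j)$ is a compact connected length space.

It is isometric to the edge of a corner of $k+1$ functions in the $(n+1)$-dimensional space $\R\times_{\cosh}X_j$. By Theorem \ref{th:edge} and the globalization theorem, it is an $(n-k)$-dimensional Alexandrov space without boundary of curvature $\ge-1$. In the Riemannian case Lemma \ref{lem:gauss} shows directly that it is a Riemannian manifold with $\sec\ge-1$. Undoing the rescaling gives (i).

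{\bf 3.} If $X_j$ has boundary, we pass to its double and replace $a_i$, $b_i$, $U$ and $F_j$ by their preimages. Comparison angles between nearest points do not decrease, so \eqref{eq:strainer} still holds. The construction is invariant under the reflection of the double, and $F_j$ is the quotient of its preimage by this reflection. Let $d_j$ be the quotient metric. The dimension, the curvature bound and (ii) all pass to the quotient.
\end{proof}

In the Riemannian case the proof uses the curvature bound only on a ball of fixed radius. So it applies to the sequences in the definition of \cite{KPT}, and Corollary \ref{cor:kpt} follows. The converse direction of the corollary is the case $k=0$ of that definition.

If the curvature operator $\mathcal R$ of $X$ is at least $-1$, then so is that of $\R\times_{\cosh}X$. Indeed, the latter equals $-1$ on $\partial_t\wedge TX$ and $(\mathcal R-\sinh^2t)/\cosh^2t$ on $\Lambda^2TX$. Together with Lemma \ref{lem:gauss} this proves Remark \ref{rem:op}.

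\begin{proof}[Proof of Theorem \ref{th:links}]
After rescaling and passing to a subsequence, the manifolds $(X_j,x_j)$ converge to the cone $T_zZ$, and their lower curvature bounds tend to $0$. Fix $0<\theta<\frac12$, and put $\eps=\theta/60$ and $R=200/\eps$. On $U=\{|\dist_{x_j}-\theta|<\eps/2000\}$ let $f$ and $g$ be smoothings of
\[
\dist_{\partial B_R(x_j)}-(R-\theta)\qquad\text{and}\qquad\dist_{x_j}-\theta .
\]
Since the limit is a cone, $f+g\to0$ uniformly on $U$. For the same reason, the comparison angle at a point of $U$ between $x_j$ and a nearest point of $\partial B_R(x_j)$ tends to $\pi$. So \eqref{eq:strainer} holds with $k=1$ and $\delta=\delta_j\to0$. For large $j$ the function $f$ is $\frac2R$-concave and $g$ is $\frac2\theta$-concave. Hence Proposition \ref{prop:cone} applies to $f$ and $h=\theta g/30$.

The set $F=\{f=0\}$ is a closed hypersurface, and by Lemma \ref{lem:gauss} the metric $d_F$ has $\sec\ge-1$. As $j\to\infty$, $\sup_F|h|\to0$, and $F$ converges to the sphere of radius $\theta$ in $T_zZ$.

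Let points $x,x'\in F$ converge to points $v,v'$ of this sphere. By lower semicontinuity of length, $\liminf d_F(x,x')\ge\sqrt2\,\theta\angle(v,v')$. For the reverse inequality, divide a shortest arc from $v$ to $v'$ in the sphere into pieces shorter than a small number $\ell_0$, and approximate the division points by points of $F$. By Lemma \ref{lem:slope}, \eqref{eq:bilip} applies to consecutive points with $\beta=3\delta_j+2\ell_0/\theta$. Letting $j\to\infty$ and then $\ell_0\to0$ gives $\limsup d_F(x,x')\le\sqrt2\,\theta\angle(v,v')$.

So the manifolds $(F,d_F/(\sqrt2\,\theta))$ converge to $\Sigma_z$ and have $\sec\ge-2\theta^2$. A diagonal sequence with $\theta\to0$ proves the theorem.
\end{proof}

\begin{example}\label{example}
We show that the metric of the fiber has to be changed in Theorem \ref{main}. Let $X=\R\times T^2$, where $T^2$ is the flat torus made from the square $[-\epsilon,\epsilon]^2$. As $\epsilon\to0$ these flat manifolds collapse to $\R$.

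A regular fiber is a component of the unit sphere around the point $(0,0,0)$. With its induced length metric, it is the region $\{|y_1|,|y_2|\le\epsilon\}$ of a round unit hemisphere, with opposite sides glued. The sides are arcs of small circles, and the region is concave along them. Near an interior point of a side, the glued metric is
\[
ds^2+\cos^2(s_0-|s|)\,d\vartheta^2,\qquad\sin s_0=\epsilon .
\]
The warping function has a convex corner at $s=0$. So negative curvature concentrates along the seam, and the induced metric has no lower curvature bound at all.
\end{example}

\end{document}
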